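\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\defeq}{\coloneqq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ov}{ov}

\title[Ramsey numbers and graphs without large books]{Off-diagonal Ramsey numbers and Shearer's bound for graphs without large books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every fixed $r\ge4$,
\[
R(r,t)\le\Bigl(\frac1{(r-2)!}+o(1)\Bigr)\frac{t^{r-1}}{(\log t)^{r-2}}.
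\]
This improves the 2001 bound of Li, Rousseau, and Zang by a factor of $(r-2)!$. We deduce it from an extension of the bounds of Shearer and Molloy for triangle-free graphs: if $G$ has maximum degree $\Delta$ and each edge lies in at most $\Delta\exp(-(\log\Delta)^{\gamma})$ triangles, where $\gamma>2/3$ is fixed, then $\chi(G)\le(1+o(1))\Delta/\log\Delta$. No assumption is made on the common neighborhoods of nonadjacent vertices. We also obtain versions for the average degree and for fractional coloring with local demands, again with leading constant one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
The \emph{Ramsey number} $R(r,t)$ is the least $n$ for which every $n$-vertex graph has a clique of size $r$ or an independent set of size $t$. For fixed $r$, Erd\H os and Szekeres~\cite{ES} proved that $R(r,t)\le\binom{r+t-2}{r-1}\le t^{r-1}$, and Ajtai, Koml\'os, and Szemer\'edi~\cite{AKSz} saved a factor of order $(\log t)^{r-2}$. Shearer~\cite{She} then showed that an $n$-vertex triangle-free graph $G$ of average degree $d$ has independence number
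\begin{equation}\label{eq:shearer}
\alpha(G)\ge(1-o(1))\frac{n\log d}{d},
\end{equation}
which gives $R(3,t)\le(1+o(1))t^2/\log t$. In 2001, Li, Rousseau, and Zang~\cite{LRZ} extended his method to obtain
\begin{equation}\label{eq:lrz}
R(r,t)\le(1+o(1))\frac{t^{r-1}}{(\log t)^{r-2}}.
\end{equation}
After the work of Mattheus and Verstraete~\cite{MV}, recent preprints have shown that both exponents in~\eqref{eq:lrz} are correct~\cite{OAI5,OAI6,LZ}.

OpenAI~\cite{OAI} recently proved the conjecture of Ajtai, Erd\H os, Koml\'os, and Szemer\'edi~\cite{AEKS} that $K_r$-free graphs satisfy~\eqref{eq:shearer} up to a factor depending on $r$. Davies, Dhawan, Methuku, Nguyen, and Seo~\cite{DDMNS} extended this theorem to fractional coloring with local demands. The constants in these results are too small to improve~\eqref{eq:lrz}. The authors of~\cite{DDMNS} asked whether~\eqref{eq:shearer} itself holds for $K_r$-free graphs, and they observed that a positive answer would improve~\eqref{eq:lrz} by a factor of $(r-2)!$. We obtain this improvement unconditionally.

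\begin{theorem}\label{thm:ramsey}
For every fixed $r\ge4$, as $t\to\infty$,
\[
R(r,t)\le(1+o(1))\frac{t^{r-1}}{(r-2)!\,(\log t)^{r-2}}.
\]
In particular, $R(4,t)\le(1/2+o(1))t^3/(\log t)^2$.
\end{theorem}

The proof uses only one feature of Ramsey graphs beyond their degrees. A \emph{book} is a set of triangles with a common edge. Let $b(G)$ be the largest number of triangles containing one edge of $G$, with $b(G)=0$ if there are no edges. If $G$ is $K_r$-free and $\alpha(G)<t$, then $b(G)<R(r-2,t)$. This is smaller by a power of $t$ than the available bound on the degrees of $G$.

Suppose that $G$ has maximum degree $\Delta$ and $b(G)\le\Delta/f$. Then each neighborhood spans at most $\Delta^2/f$ edges. Under this weaker condition, Alon, Krivelevich, and Sudakov~\cite{AKS} proved that the chromatic number satisfies $\chi(G)=O(\Delta/\log f)$; see~\cite{Vu,DKPS,HP} for list versions and better constants. The estimate behind~\eqref{eq:lrz} is of the same kind, namely $\alpha(G)\ge(1-o(1))n\log f/\Delta$. Under the weaker condition, $\log f$ has the correct order. To see this, take a triangle-free $f$-regular graph with independence ratio $O(\log f/f)$ and replace every vertex by a large clique.

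In this example, an edge inside one of the cliques lies in $\Delta-1$ triangles. We show that if \emph{every} edge lies in few triangles, then $\log f$ can be replaced by $\log\Delta$. Throughout the paper we fix $\gamma\in(2/3,1)$ and put
\[
g(x)=g_\gamma(x)\defeq x\exp\bigl(-(\log x)^\gamma\bigr).
\]
For large $x$, this function is increasing and exceeds $x^{1-c}$ for any fixed $c>0$.

\begin{theorem}\label{thm:chi}
If $G$ has maximum degree at most $\Delta$ and $b(G)\le g(\Delta)$, then, as $\Delta\to\infty$,
\[
\chi(G)\le(1+o(1))\frac{\Delta}{\log\Delta}.
\]
\end{theorem}

For $b(G)=0$, this is Molloy's bound~\cite{Mol}, which sharpened a theorem of Johansson~\cite{Joh}. Graphs of large girth show that it is within a factor of $2+o(1)$ of the truth~\cite{Bol}. For independent sets, the average degree suffices.

\begin{theorem}\label{thm:alpha}
If $G$ has $n$ vertices, average degree at most $d$, and $b(G)\le g(d)$, then~\eqref{eq:shearer} holds as $d\to\infty$.
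\end{theorem}

We do not settle the question of~\cite{DDMNS} for all degrees, but we answer it for sufficiently dense graphs. For $r=4$, the following result applies once $d\ge n^{1/2+c}$.

\begin{corollary}\label{cor:dense}
Fix $r\ge4$ and $c>0$. Every $n$-vertex $K_r$-free graph of average degree $d\ge n^{1-1/(r-2)+c}$ satisfies~\eqref{eq:shearer}.
\end{corollary}

\subsection{Local demands}
Martinsson and Steiner~\cite{MS} proved that every triangle-free graph has a random independent set containing each vertex $v$ with probability at least $(1-o(1))\log d(v)/d(v)$. Their theorem also extends to our setting.

\begin{theorem}\label{thm:local}
For every $\eps>0$, there is $d_0$ with the following property. Let $G$ be a graph in which each edge $uv$ with $d(u)\ge d(v)\ge d_0$ lies in at most $g(d(u))$ triangles. Then $G$ has a random independent set $I$ such that
\[
\Prob(v\in I)\ge(1-\eps)\frac{\log d(v)}{d(v)}\qquad\text{whenever }d(v)\ge d_0.
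\]
\end{theorem}

All the results above follow from one construction. Its second and third properties are used only for \hyperref[thm:chi]{Theorem~\ref*{thm:chi}}.

\begin{theorem}\label{thm:process}
Fix $\eps\in(0,1/4)$ and $C\ge2$. Let $\Delta$ be a sufficiently large real number, and put $L\defeq\log\Delta$ and $K\defeq L^C$. Every graph $G$ with maximum degree at most $\Delta$ and $b(G)\le g(\Delta)$ has a random independent set $I$ with the following properties.
\begin{enumerate}[(i)]
\item\label{it:marginal} For every vertex $v$, we have $\Prob(v\in I)\ge(1-3\eps)L/\max\{d(v),\Delta/K\}$.
\item\label{it:moment} For every vertex $v$, we have $\E|I\cap N(v)|^2\le\Delta^{1-\eps/3}$.
\item\label{it:range} There are independent random variables, one for each vertex, such that each event $\{v\in I\}$ is determined by the variables within distance $K^{14}$ of $v$.
\end{enumerate}
\end{theorem}

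\subsection{Comparison with earlier arguments}
The closest earlier results obtain the constant in~\eqref{eq:shearer} under different hypotheses. Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} obtained it when \emph{all} pairs of vertices have at most $\Delta/(2\log\Delta)^7$ common neighbors. Bradshaw, Dhawan, Methuku, and Wigal~\cite{BDMW} proved a list coloring version, assuming that all $s$-sets have at most $\Delta/(\log\Delta)^{16s}$ common neighbors. These thresholds are larger than $g(\Delta)$, but they are imposed on nonadjacent vertices as well, which is what makes degrees and common neighborhoods concentrate. Dhawan, Janzer, and Methuku~\cite{DJM} proved~\eqref{eq:shearer} for graphs excluding a fixed $3$-colorable graph. That hypothesis remains effective in every subgraph of large degree, whereas ours says nothing once the degrees fall below $b(G)$. None of these hypotheses follows from the usual degree bounds for Ramsey graphs.

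Our process starts from the mean-preserving weights of Johansson~\cite{Joh}. The exponential weight update and the change of measure at a vertex follow the argument for degenerate triangle-free graphs in~\cite{MS}. We add a second operation, which increases the weights on a nearly independent set and removes the vertices with many neighbors in it. Changes of this kind are used to increase a potential in~\cite{OAI} and~\cite[Section~5]{DDMNS}. The new point is to perform them at random, at rates given by the \emph{past} weights, and to use the resulting fall in degree to control common neighborhoods. We use none of the theorems above in our proofs.

\subsection{Notation}
Graphs are finite and simple, and logarithms are natural. We write $N(v)$ for the neighborhood of $v$, $d(v)$ for its size, and $N(u,v)\defeq N(u)\cap N(v)$. In particular, $N(v,v)=N(v)$. For a function $w$ on the vertices, $w(A)\defeq\sum_{x\in A}w(x)$. We put $x_+\defeq\max\{x,0\}$. Implied constants may depend on the fixed parameters, but not on the graph or the vertex considered.

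\section{Proof overview}
This section is informal. We take $G$ to be $\Delta$-regular, put $L=\log\Delta$ and $\ell=L^\gamma$, and think of time as continuous and bounded.

\subsection{Triangle-free graphs}
Give each vertex weight $L/\Delta$, and select each vertex $x$ at rate $w(x)$. A selection sets the weights on $N(x)$ to zero. In compensation, each weight $w(v)$ grows at exponential rate $w(N(v))$, so its mean stays constant. Let $\nu$ be the integral of $w$ over the time elapsed. A surviving vertex has weight $(L/\Delta)e^{\nu(N(v))}$, and it can take part until $\nu(N(v))$ is almost $L$.

To study $v$, we bias the probability measure by $w(v)$. If there are no triangles, then the weighted degree $w(N(v))$ is a martingale under this measure. It starts at $L$, so by convexity $v$ takes part for expected time at least $1-o(1)$. Thus $v$ is selected with probability at least $(1-o(1))L/\Delta$.

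\subsection{The cost of triangles}
In general, $w(N(v))$ drifts upward at a rate given by the weight of the triangles at $v$. This weight starts at about $e^{-\ell}$. It stays negligible provided that $\nu(N(u,v))$ stays well below $\ell$ for all edges $uv$. We therefore remove $v$ as soon as this fails for one of its edges, and we must show that such removals are rare.

The difficulty is that $S=N(u,v)$ may consist of nonadjacent vertices whose neighborhoods overlap heavily. These vertices tend to survive together, and then $w(S)$ becomes large. Since $v$ has $\Delta$ neighbors, this may well happen for some $u$.

\subsection{Bounding common neighborhoods by decreasing the degree}
A high moment calculation shows that overlap is the only way for $S$ to become heavy. More precisely, if $w(S)$ is not small, then a vertex of $S$ has, on average, $\nu$-weight $\Omega(\ell)$ of neighbors $x$ that are adjacent to a noticeable fraction of $S$.

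We use this by letting each vertex $x$ \emph{flip} at rate $\beta\nu(x)$, even after its own weight has become zero. A flip removes either $N(x)$ or all the other vertices with noticeable neighbor weight in $N(x)$. The side that is kept is rescaled to preserve its mean. Under the measure biased by $w(v)$, the side containing $v$ is always kept. Hence a heavy set $S$ makes $w(N(v))$ fall at rate $\Omega(\beta\ell\,w(S))$. As $w(N(v))$ starts at $L$ and is nonnegative, we get $\nu(S)=O(L/(\beta\ell))$, simultaneously for all $u$.

Flips also multiply each weight by about $e^{\beta L}$, ignoring logarithmic factors in the exponent. This must be much less than $e^\ell$. We therefore need $L/(\beta\ell)\ll\ell$ and $\beta L\ll\ell$. Both hold for $\beta=\ell^{-1/2}$ when $\gamma>2/3$.

\subsubsection*{Organization}
Section~\ref{sec:deduce} derives the other results from Theorem~\ref{thm:process}. Section~\ref{sec:process} defines the process. Sections~\ref{sec:triangles} and~\ref{sec:degree} estimate triangles, common neighborhoods, and degrees, and Section~\ref{sec:finish} completes the proof. Section~\ref{sec:remarks} discusses open problems.

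\section{Independent sets, colorings, and Ramsey numbers}\label{sec:deduce}
We assume Theorem~\ref{thm:process} throughout this section.

\subsection{Independent sets and Ramsey numbers}
\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
Put $\Delta\defeq d\log d$, and let $W$ be the set of vertices of degree at most $\Delta$. Then $|W|\ge(1-1/\log d)n$ and $b(G)\le g(d)\le g(\Delta)$. Apply Theorem~\ref{thm:process} to $G[W]$ with $C=2$, so that $\Delta/K\le d/\log d$. By the Cauchy--Schwarz inequality,
\[
\alpha(G)\ge\sum_{v\in W}\frac{(1-3\eps)\log d}{d(v)+d/\log d}
\ge\frac{(1-3\eps)|W|^2\log d}{nd(1+1/\log d)}.
\]
The result follows because $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
We prove the bound for all $r\ge2$ by induction, starting from $R(2,t)=t$. Let $r\ge3$, and let $G$ be a $K_r$-free graph with $n=R(r,t)-1$ vertices and $\alpha(G)<t$. Each neighborhood is $K_{r-1}$-free. By induction, all degrees are bounded by a number
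\[
d=(1+o(1))\frac{t^{r-2}}{(r-3)!\,(\log t)^{r-3}}.
\]
The common neighborhood of an edge is $K_{r-2}$-free, so for large $t$,
\[
b(G)<R(r-2,t)\le t^{r-3}\le d^{1-1/r}\le g(d).
\]
Theorem~\ref{thm:alpha} gives $n\le(1+o(1))td/\log d$. Since $\log d=(r-2+o(1))\log t$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Put $t\defeq\lceil n\log d/d\rceil$, which is at most $n^{1/(r-2)}$ for large $n$. We may assume $\alpha(G)<t$. Then $b(G)<t^{r-3}\le dn^{-c}\le d^{1-c}$, and Theorem~\ref{thm:alpha} applies.
\end{proof}

\subsection{Local demands}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
It suffices to obtain the factor $1-5\eps$ for $\eps<1/4$. Put $k\defeq\lceil1/\eps\rceil$, take $d_0$ large, and define
\[
d_{j+1}\defeq d_j(\log d_j)^2,\qquad V_j\defeq\{v:d_j\le d(v)<d_{j+1}\}\qquad(j\ge0).
\]
Choose a uniformly random residue modulo $k$, and discard the classes $V_j$ whose indices have this residue. The remaining indices form maximal runs of fewer than $k$ consecutive integers.

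For a run $j,\dots,j'$, put $W\defeq V_j\cup\dots\cup V_{j'}$ and $\Delta\defeq d_{j'+1}$. Every $v\in W$ satisfies $\Delta/(\log\Delta)^{2k}\le d(v)\le\Delta$, and $b(G[W])\le g(\Delta)$. Apply Theorem~\ref{thm:process} to $G[W]$ with $C=2k$. After randomly discarding vertices from the resulting independent set, we may assume that it contains each $v\in W$ with probability exactly $(1-3\eps)\log d(v)/d(v)$.

Sample these sets independently for the different runs. From their union, remove every vertex that has a sampled neighbor in a later run. The result is an independent set $I$. A neighbor of $v\in W$ in a later run has degree at least $d_{j'+2}=\Delta(\log\Delta)^2$. Thus, given that $v$ was sampled, it is removed with probability at most $\Delta\log d_{j'+2}/d_{j'+2}\le\eps$. The class of $v$ is discarded with probability at most $\eps$, so $\Prob(v\in I)\ge(1-\eps)^2(1-3\eps)\log d(v)/d(v)$.
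\end{proof}

\subsection{Colorings}
We use the Lov\'asz Local Lemma~\cite{EL} in the following form. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D\ge1$ of the others. If $4pD\le1$, then with positive probability none of them occurs.

\begin{lemma}\label{lem:batch}
Fix $\eps\in(0,1/10)$ and let $\Delta$ be large. If $G$ has maximum degree at most $\Delta$ and $b(G)\le g(\Delta)$, then one can remove at most $\eps\Delta/\log\Delta$ independent sets from $G$ so that the remaining graph has maximum degree at most $\Delta'\defeq(1-\eps+5\eps^2)\Delta$.
\end{lemma}
\begin{proof}
Put $k\defeq\lfloor\eps\Delta/L\rfloor$, and take independent samples $I_1,\dots,I_k$ from Theorem~\ref{thm:process} with $C=2$. For a vertex $v$, put $Y_j\defeq|N(v)\setminus(I_1\cup\dots\cup I_j)|$ and $X_j\defeq Y_{j-1}-Y_j\ge0$.

Condition on $I_1,\dots,I_{j-1}$, and suppose that $Y_{j-1}>\Delta'$. By \ref{it:marginal} and \ref{it:moment}, $X_j$ has conditional mean at least $(1-4\eps)L$ and conditional second moment at most $\Delta^{1-\eps/3}$. Put $\theta\defeq\Delta^{-1+\eps/4}$ and $\mu\defeq(1-4\eps)L-1$. Since $e^{-x}\le1-x+x^2$ for $x\ge0$, the conditional mean of $e^{-\theta X_j}$ is at most $e^{-\theta\mu}$. As $Y_j$ is nonincreasing, iteration gives
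\[
\E\bigl[e^{-\theta(Y_0-Y_k)}\ind_{\{Y_k>\Delta'\}}\bigr]\le e^{-\theta k\mu}.
\]
We have $Y_0\le\Delta$ and $k\mu=(\eps-4\eps^2-o(1))\Delta$, so
\[
\Prob(Y_k>\Delta')\le e^{\theta(\Delta-\Delta'-k\mu)}\le\exp(-\eps^2\Delta^{\eps/4}/2).
\]
By \ref{it:range}, this event is mutually independent of the corresponding events at all but $\exp(O(L^{29}))$ other vertices. The Local Lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
Fix $\gamma'\in(2/3,\gamma)$ and $\eps\in(0,1/10)$. Put $L\defeq\log\Delta$ and $\Delta_j\defeq(1-\eps+5\eps^2)^j\Delta$. While $\Delta_j\ge\Delta/L^2$, we have $b(G)\le g_\gamma(\Delta)\le g_{\gamma'}(\Delta_j)$. We may therefore apply Lemma~\ref{lem:batch} repeatedly, with $\gamma'$ in place of $\gamma$, until the maximum degree is below $\Delta/L^2$. Color the remaining graph greedily. The number of colors used is at most
\[
\sum_{j\ge0}\frac{\eps\Delta_j}{L-2\log L}+\frac{\Delta}{L^2}+1=\frac{1+o(1)}{1-5\eps}\cdot\frac\Delta L.
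\]
Again, $\eps$ is arbitrary.
\end{proof}

\section{The process and the change of measure}\label{sec:process}
Fix $\eps,C,\Delta,L,K$, and $G$ as in Theorem~\ref{thm:process}. The main parameters are
\[
a\defeq\frac L\Delta,\qquad \ell\defeq L^\gamma,\qquad \kappa\defeq\frac{\ell}{20},\qquad \beta\defeq\ell^{-1/2}.
\]
Writing $b\defeq b(G)$, we have $ab\le Le^{-\ell}$. We also need the auxiliary parameters
\[
q\defeq\frac1{4K^3},\qquad J\defeq\lceil2K^{13}\rceil,\qquad h\defeq\frac{2K}{J}\le K^{-12},\qquad \beta_i\defeq\frac{\beta}{1+ih}.
\]
There are $J$ rounds, each of duration $h$. We will often use that $K\ge L^2$ and that every fixed power of $K$ is $e^{o(\ell)}$.

\subsection{The process}
At time $i\in\{0,\dots,J\}$, each vertex $v$ has a \emph{weight} $w_i(v)\ge0$ and a \emph{bonus} $B_i(v)$. Initially $w_0(v)=a$ and $B_0(v)=1$. We call $v$ \emph{active} at time $i$ if $w_i(v)>0$. Define
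\[
\nu_i\defeq h\sum_{j<i}w_j,\qquad \Lambda_i(v)\defeq w_i(N(v)),\qquad z_i(u,v)\defeq w_i(N(u,v)),
\]
and
\[
U_i(x)\defeq\{v\notin N(x):z_i(x,v)\ge K^{-2}\}.
\]
For $0\le i<J$, round $i$ consists of the following steps. Given the earlier rounds, all selections and flips in round $i$ are mutually independent.

\begin{enumerate}[label=\arabic*.,itemsep=4pt]
\item \textbf{Select.} Select each vertex $x$ with probability $1-e^{-hw_i(x)}$. Put $\sigma_i(v)\defeq0$ if a neighbor of $v$ is selected, and $\sigma_i(v)\defeq e^{h\Lambda_i(v)}$ otherwise.

\item \textbf{Flip.} For each vertex $x$, active or not, put $\pi_i(x)\defeq h\beta_i\nu_i(x)$. Choose a random function $f_{i,x}$ on the vertices according to the following table.
\[
\begin{array}{c|ccc}
\text{Probability}&\text{on }N(x)&\text{on }U_i(x)&\text{elsewhere}\\\hline
1-\pi_i(x)&1&1&1\\
q\,\pi_i(x)&1/q&0&1\\
(1-q)\,\pi_i(x)&0&1/(1-q)&1
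\end{array}
\]

\item \textbf{Update.} For every vertex $v$, put
\[
F_i(v)\defeq\sigma_i(v)\prod_xf_{i,x}(v),\qquad \widetilde w_{i+1}(v)\defeq w_i(v)F_i(v),\qquad B_{i+1}(v)\defeq B_i(v)\prod_xf_{i,x}(v).
\]

\item \textbf{Remove.} Put $w_{i+1}(v)\defeq\widetilde w_{i+1}(v)$ if all four conditions below hold, and put $w_{i+1}(v)\defeq0$ otherwise. We call these the conditions for $v$ at time $i+1$.
\begin{enumerate}[label=(R\arabic*),ref=(R\arabic*)]
\item\label{R1} $\nu_{i+1}(N(v))\le(1-\eps)L$.
\item\label{R2} $\widetilde w_{i+1}(N(v))\le K$.
\item\label{R3} $B_{i+1}(v)\le e^\kappa$.
\item\label{R4} $\nu_{i+1}(N(u,v))\le\kappa$ for every $u\in N(v)$.
\end{enumerate}
\end{enumerate}

Let $I$ be the set of vertices $v$ for which, in some round, $v$ is selected and no neighbor of $v$ is selected. The neighbors of a selected vertex are inactive at all later times, so $I$ is independent.

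If $v$ is active at time $i$, then no neighbor of $v$ was selected before round $i$, and
\begin{equation}\label{eq:weight}
w_i(v)=a\,e^{\nu_i(N(v))}B_i(v),\qquad 1\le B_i(v)\le e^\kappa,\qquad \nu_i(N(v))\le(1-\eps)L,\qquad \Lambda_i(v)\le K.
\end{equation}
Consequently, every weight satisfies
\begin{equation}\label{eq:small}
w_i(v)\le L\Delta^{-\eps}e^\kappa\le\Delta^{-\eps/2}.
\end{equation}
By induction on $i$, it follows that $\pi_i(x)\le1$, so the process is well defined. For every $v$ active at time $i$, we also have
\begin{equation}\label{eq:Umass}
\sum_{x:\,v\in U_i(x)}\nu_i(x)\le K^2\sum_x\nu_i(x)z_i(x,v)=K^2\sum_{y\in N(v)}w_i(y)\nu_i(N(y))\le LK^3.
\end{equation}

Let $\cF_i$ be the $\sigma$-algebra generated by the rounds before round $i$. Given $\cF_i$, the factors $\sigma_i(v)$ and $f_{i,x}(v)$, for fixed $v$, are independent and have mean one. Hence $\E[F_i(v)\mid\cF_i]=1$, and in particular $\E w_i(v)\le a$.

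\subsection{The change of measure}
Fix a vertex $v$, and put
\[
\lambda\defeq\frac{\Delta}{\max\{d(v),\Delta/K\}}\in[1,K],\qquad J_v\defeq\lceil2\lambda/h\rceil\le J.
\]
Then $\Lambda_0(v)\le L/\lambda$. Let $\tau$ be the least $i\le J_v$ such that $v$ is inactive at time $i$, and put $\tau\defeq J_v$ if there is no such $i$. The products $Z_i\defeq\prod_{j<\min\{i,\tau\}}F_j(v)$ form a nonnegative martingale of mean one. Let $\Prob_v$ be the probability measure with density $Z_J$ with respect to $\Prob$, and write $\E_v$ for its expectation.

For $i<J_v$, we have $w_i(v)=aZ_i\ind_{\{i<\tau\}}$. Thus, for $\cF_i$-measurable $X$ and $\cF_{i+1}$-measurable $Y$,
\begin{align}
\E_v[\ind_{\{i<\tau\}}X]&=a^{-1}\E[w_i(v)X],\label{eq:tilt}\\
\E_v[Y\mid\cF_i]&=\E[F_i(v)Y\mid\cF_i]\qquad\text{on }\{i<\tau\}.\label{eq:tiltstep}
\end{align}
Under $\Prob_v$, almost surely $F_i(v)>0$ for all $i<\tau$. So either $\tau=J_v$, or one of \ref{R1}--\ref{R4} fails for $v$ at time $\tau$. Our aim is to show that $\E_v[h\tau]$ is at least about $\lambda$.

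The estimates concern three quantities:
\[
T_i\defeq\sum_{u\in N(v)}w_i(u)z_i(u,v),\qquad
\Gamma_i\defeq\sum_{x\in N(v)}\nu_i(x)z_i(x,v),\qquad
H_i\defeq\sum_{x:\,v\in U_i(x)}\nu_i(x)z_i(x,v).
\]
The first two are weighted counts of triangles at $v$. The third governs the rate at which flips remove weight from $N(v)$.

\section{Triangles and common neighborhoods}\label{sec:triangles}

\subsection{Products of weights}
For a sequence $\mathbf y=(y_1,\dots,y_k)$ of vertices, with repetitions allowed, define its \emph{overlap} at time $i$ by
\begin{equation}\label{eq:overlap}
\ov_i(\mathbf y)\defeq\sum_{j=1}^k\nu_i(N(y_j))-\nu_i\Bigl(\bigcup_{j=1}^kN(y_j)\Bigr)=\sum_x\nu_i(x)\bigl(|\{j:y_j\in N(x)\}|-1\bigr)_+.
\end{equation}
For a fixed vertex set $A$, put
\[
M_i(A)\defeq e^{\nu_i(A)}\ind_{\{\text{no vertex of $A$ is selected before round $i$}\}}.
\]
Given $\cF_i$, round $i$ selects no vertex of $A$ with probability $e^{-hw_i(A)}$. Hence $M_i(A)$ is a martingale of mean one under $\Prob$.

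\begin{lemma}\label{lem:product}
For every sequence $\mathbf y=(y_1,\dots,y_k)$, every time $i$, and every $s\ge0$,
\[
\E\Bigl[\ind_{\{\ov_i(\mathbf y)\le s\}}\prod_{j=1}^kw_i(y_j)\Bigr]\le(ae^\kappa)^ke^s.
\]
\end{lemma}
\begin{proof}
The expression inside the expectation vanishes unless every $y_j$ is active. By~\eqref{eq:weight}, it is therefore at most $(ae^\kappa)^ke^sM_i(\bigcup_jN(y_j))$.
\end{proof}

\subsection{The triangle bound}
\begin{lemma}\label{lem:triangles}
For every $i<J_v$, we have $\E_v[\ind_{\{i<\tau\}}(T_i+\Gamma_i)]\le e^{-\ell/2}$.
\end{lemma}
\begin{proof}
Let $v,u,x$ form a triangle, and let $j\le i$. If all three vertices are active at time $j$, then \ref{R4} gives $\ov_j(v,u,x)\le3\kappa$. By Lemma~\ref{lem:product},
\[
\E[w_j(v)w_j(u)w_j(x)]\le a^3e^{6\kappa}.
\]
Put $A\defeq N(u)\cup N(v)$, and let $\mathcal A\in\cF_j$ be the event that $u$ and $v$ are active at time $j$. From~\eqref{eq:weight} and \ref{R4}, we obtain
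\[
w_i(v)w_i(u)\le a^2e^{3\kappa}M_i(A)\ind_{\mathcal A}
\qquad\text{and}\qquad
a^2M_j(A)\ind_{\mathcal A}\le w_j(v)w_j(u).
\]
Since $\E[M_i(A)\mid\cF_j]=M_j(A)$, it follows that
\[
\E[w_i(v)w_i(u)w_j(x)]\le e^{3\kappa}\,\E[w_j(v)w_j(u)w_j(x)]\le a^3e^{9\kappa}.
\]
Now $T_i+\Gamma_i$ is the sum of $w_i(u)\bigl(w_i(x)+h\sum_{j<i}w_j(x)\bigr)$ over the at most $\Delta b$ ordered pairs $(u,x)$ that form a triangle with $v$. By~\eqref{eq:tilt}, the expectation in the statement is at most
\[
(1+2K)\Delta b\,a^2e^{9\kappa}\le3KL^2e^{-11\ell/20}\le e^{-\ell/2}.\qedhere
\]
\end{proof}

\subsection{Heavy common neighborhoods}
The next lemma bounds the weights of all the sets $N(u,v)$, for $u\in N(v)$, by a single quantity.

\begin{lemma}\label{lem:heavy}
With $\Prob_v$-probability $1-o(1)$, we have
\begin{equation}\label{eq:heavy}
z_i(u,v)\le\frac1K+\frac4\kappa(H_i+\Gamma_i)\qquad\text{for all }i<\tau\text{ and }u\in N(v).
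\end{equation}
\end{lemma}
\begin{proof}
\emph{1. Sequences with small overlap have little weight.}
Put $m\defeq\lceil8L/\ell\rceil\le L$. For $u\in N(v)$ and $i<J_v$, define
\[
W_{i,u}\defeq K^m\sum_{\mathbf y\in N(u,v)^m}\ind_{\{\ov_i(\mathbf y)\le m\kappa\}}\prod_{j=1}^mw_i(y_j).
\]
If $v$ is active, then appending $v$ to a sequence increases its overlap by at most $\nu_i(N(v))\le L$. Since $|N(u,v)|\le b$, equation~\eqref{eq:tilt} and Lemma~\ref{lem:product} give
\[
\E_v[\ind_{\{i<\tau\}}W_{i,u}]\le e^{\kappa+L}\bigl(Kab\,e^{2\kappa}\bigr)^m\le\Delta^2e^{-m\ell/2}\le\Delta^{-2}.
\]
By Markov's inequality and a union bound, with $\Prob_v$-probability at least $1-2J/\Delta$ we have $W_{i,u}\le1/2$ for all $i<\tau$ and $u\in N(v)$. Fix an outcome with this property. We show that it satisfies~\eqref{eq:heavy}.

\smallskip
\emph{2. A heavy set has large overlap.}
Fix $i<\tau$ and $u\in N(v)$, and write $S\defeq N(u,v)$ and $z\defeq w_i(S)$. We may assume that $z>1/K$. Draw $y_1,\dots,y_m$ independently from $S$, with probabilities proportional to $w_i$. The overlap is at most $m\kappa$ with probability $W_{i,u}/(Kz)^m\le1/2$. Its mean is therefore at least $m\kappa/2$.

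Put $p_x\defeq w_i(S\cap N(x))/z$. The number of indices $j$ with $y_j\in N(x)$ is a binomial variable $X$ with parameters $m$ and $p_x$. Since $(X-1)_+\le\min\{X,\binom X2\}$, equation~\eqref{eq:overlap} gives
\[
\frac{m\kappa}{2}\le\sum_x\nu_i(x)\min\{mp_x,m^2p_x^2\}.
\]
Moreover, $\sum_x\nu_i(x)p_x=z^{-1}\sum_{y\in S}w_i(y)\nu_i(N(y))\le L$. The terms with $p_x<1/K$ thus contribute at most $m^2L/K\le m\le m\kappa/4$. We conclude that
\begin{equation}\label{eq:witness}
\sum_{x:\,p_x\ge1/K}\nu_i(x)p_x\ge\frac\kappa4.
\end{equation}

\emph{3. The overlap contributes to $H_i+\Gamma_i$.}
As $S\subseteq N(v)$, each $x$ in~\eqref{eq:witness} satisfies $z_i(x,v)\ge p_xz\ge K^{-2}$. So either $x\in N(v)$ or $v\in U_i(x)$. Multiplying~\eqref{eq:witness} by $z$ yields $H_i+\Gamma_i\ge z\kappa/4$, as required.
\end{proof}

\section{Decreasing the weighted degree}\label{sec:degree}
Abbreviate $\Lambda_i(v)$ to $\Lambda_i$. Put $\widetilde\Lambda_0\defeq\Lambda_0$ and $\widetilde\Lambda_i\defeq\widetilde w_i(N(v))$ for $i\ge1$, so that $\Lambda_i\le\widetilde\Lambda_i$. Define the error term
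\[
\xi_i\defeq\frac hq(T_i+\Gamma_i)+36h^2K^9.
\]
By Lemma~\ref{lem:triangles} and the identity $hJ=2K$,
\begin{equation}\label{eq:error}
\E_v\sum_{i<\tau}\xi_i\le\frac{2K}{q}e^{-\ell/2}+72hK^{10}\le\frac1K\le\frac1\lambda.
\end{equation}

\subsection{One round}
\begin{lemma}\label{lem:drift}
On the event $\{i<\tau\}$, we have
\[
\E_v[\widetilde\Lambda_{i+1}\mid\cF_i]\le\Lambda_i-\tfrac12h\beta_iH_i+\xi_i.
\]
\end{lemma}
\begin{proof}
All expectations in this proof are conditional on $\cF_i$. By~\eqref{eq:tiltstep}, the left side equals $\sum_{u\in N(v)}w_i(u)\E[F_i(u)F_i(v)]$. The selection factors satisfy
\[
\E[\sigma_i(u)\sigma_i(v)]=\exp\bigl(h\Lambda_i(u)+h\Lambda_i(v)-hw_i(N(u)\cup N(v))\bigr)=e^{hz_i(u,v)}.
\]
The flip factors satisfy $\E[f_{i,x}(u)f_{i,x}(v)]=1+\pi_i(x)c_x(u)$, where
\[
c_x(u)\defeq\begin{cases}
1/q-1,&\text{if }u,v\in N(x),\\
q/(1-q),&\text{if }u,v\in U_i(x),\\
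-1,&\text{if one of $u,v$ lies in $N(x)$ and the other in $U_i(x)$},\\
0,&\text{otherwise}.
\end{cases}
\]
By independence, $\E[F_i(u)F_i(v)]\le e^{s(u)}$, where
\[
s(u)\defeq hz_i(u,v)+h\beta_i\sum_x\nu_i(x)c_x(u).
\]
Equations~\eqref{eq:weight} and~\eqref{eq:Umass} give $|s(u)|\le h(K+L/q+LK^3)\le6hK^4\le1$. Using $e^s\le1+s+s^2$ for $|s|\le1$ and $\Lambda_i\le K$, we obtain
\begin{equation}\label{eq:expand}
\E_v[\widetilde\Lambda_{i+1}]\le\Lambda_i+hT_i+h\beta_i\sum_x\nu_i(x)\sum_{u\in N(v)}w_i(u)c_x(u)+36h^2K^9.
\end{equation}

Consider the inner sum. If $x\in N(v)$, it is at most $z_i(x,v)/q$. If $v\in U_i(x)$, it is at most
\[
-z_i(x,v)+2q\Lambda_i\le-z_i(x,v)+\frac1{2K^2}\le-\frac12z_i(x,v).
\]
For every other $x$, it is zero. The double sum in~\eqref{eq:expand} is therefore at most $\Gamma_i/q-H_i/2$. The lemma follows because $\beta_i\le1$ and $q\le1$.
\end{proof}

\subsection{Summing over the rounds}
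\begin{lemma}\label{lem:sums}
We have
\[
\E_v\widetilde\Lambda_\tau\le L+1,\qquad
\E_v\sum_{i<\tau}hH_i\le\frac{6(L+1)}{\beta},\qquad
\E_v\sum_{i<\tau}h\Lambda_i^2\le\frac{L(L+1)}{\lambda}.
\]
\end{lemma}
\begin{proof}
For $i<\tau$, we have $ih<2\lambda$, and hence $\beta_i\ge\beta/(3\lambda)$. Replace $\Lambda_i$ by $\widetilde\Lambda_i$ in Lemma~\ref{lem:drift}, and sum over $i<\tau$. With~\eqref{eq:error}, this gives
\[
\E_v\widetilde\Lambda_\tau+\frac{\beta}{6\lambda}\E_v\sum_{i<\tau}hH_i\le\Lambda_0+\frac1\lambda\le\frac{L+1}{\lambda}.
\]
Both terms on the left are nonnegative, which proves the first two bounds.

For the third, put $A_i\defeq L-\nu_i(N(v))$. On $\{i<\tau\}$, the variable $A_{i+1}=A_i-h\Lambda_i$ is $\cF_i$-measurable and satisfies $0\le\eps L-hK\le A_{i+1}\le L$. By Lemma~\ref{lem:drift},
\[
\E_v[A_{i+1}\widetilde\Lambda_{i+1}\mid\cF_i]\le A_{i+1}(\Lambda_i+\xi_i)\le A_i\widetilde\Lambda_i-h\Lambda_i^2+L\xi_i.
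\]
Sum over $i<\tau$, and use $A_\tau\widetilde\Lambda_\tau\ge0$, $A_0\widetilde\Lambda_0\le L^2/\lambda$, and~\eqref{eq:error}.
\end{proof}

\section{The inclusion probabilities}\label{sec:finish}

\subsection{The lifetime of a vertex}
We first show that \ref{R1} is the only condition that is likely to fail. This is where we use $\gamma>2/3$.

\begin{lemma}\label{lem:rare}
Let $\mathcal B$ be the event that at least one of \ref{R2}, \ref{R3}, and \ref{R4} fails for $v$ at time $\tau$. Then $\Prob_v(\mathcal B)=o(1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sums} and Markov's inequality, \ref{R2} fails with probability at most $(L+1)/K=o(1)$.

For \ref{R3}, equation~\eqref{eq:tiltstep} and the independence of the factors give, on $\{i<\tau\}$,
\[
\E_v[\log f_{i,x}(v)\mid\cF_i]=\E[f_{i,x}(v)\log f_{i,x}(v)\mid\cF_i],
\]
where $0\log0=0$. This equals $\pi_i(x)\log(1/q)$ if $x\in N(v)$. It equals $-\pi_i(x)\log(1-q)\le2q\pi_i(x)$ if $v\in U_i(x)$, and it is zero otherwise. Since $\sum_{i<J}h\beta_i=O(\beta\log L)$, equations~\eqref{eq:weight} and~\eqref{eq:Umass} imply that
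\[
\E_v\log B_\tau(v)\le\sum_{i<J}h\beta_i\bigl(L\log(1/q)+2qLK^3\bigr)=O\bigl(L^{1-\gamma/2}(\log L)^2\bigr)=o(\kappa).
\]
Under $\Prob_v$, almost surely $\log B_\tau(v)\ge0$. By Markov's inequality, \ref{R3} fails with probability $o(1)$.

Finally, suppose that~\eqref{eq:heavy} holds. Since $h\tau\le2K$, every $u\in N(v)$ satisfies
\[
\nu_\tau(N(u,v))=\sum_{i<\tau}hz_i(u,v)\le2+\frac4\kappa\sum_{i<\tau}h(H_i+\Gamma_i).
\]
The right side does not depend on $u$. By Lemmas~\ref{lem:triangles} and~\ref{lem:sums}, its mean under $\Prob_v$ is
\[
O\Bigl(1+\frac{L}{\beta\kappa}\Bigr)=O(L^{1-\gamma/2})=o(\kappa).
\]
Markov's inequality and Lemma~\ref{lem:heavy} now show that \ref{R4} fails with probability $o(1)$.
\end{proof}

\begin{lemma}\label{lem:life}
We have $\E_v[h\tau]\ge(1-2\eps-o(1))\lambda$.
\end{lemma}
\begin{proof}
We claim that, $\Prob_v$-almost surely,
\begin{equation}\label{eq:life}
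h\tau\ge2\lambda(1-\eps)-\frac{\lambda^2}{L^2}\sum_{i<\tau}h\Lambda_i^2-2\lambda\ind_{\mathcal B}.
\end{equation}
This is clear if $\mathcal B$ occurs. It is also clear if $\tau=J_v$, since then $h\tau\ge2\lambda$. In the remaining case, \ref{R1} fails at time $\tau$, so $\sum_{i<\tau}h\Lambda_i>(1-\eps)L$. Then~\eqref{eq:life} follows by multiplying the inequality $1\ge2\lambda\Lambda_i/L-(\lambda\Lambda_i/L)^2$ by $h$ and summing over $i<\tau$.

Taking expectations and applying Lemmas~\ref{lem:sums} and~\ref{lem:rare}, we obtain
\[
\E_v[h\tau]\ge2\lambda(1-\eps)-\lambda(1+1/L)-o(\lambda).\qedhere
\]
\end{proof}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:process}]
Put $\eta\defeq2K\Delta^{-\eps/2}=o(1)$. By~\eqref{eq:small}, given $\cF_i$, a specified vertex is selected in round $i$ or later with probability at most $\eta$.

Let $\mathcal E_i$ be the event that round $i$ selects $v$ and no neighbor of $v$. Since $h\Lambda_i\le hK=o(1)$ when $v$ is active,
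\[
\Prob(\mathcal E_i)=\E\bigl[(1-e^{-hw_i(v)})e^{-h\Lambda_i}\bigr]\ge(1-o(1))h\,\E w_i(v).
\]
The events that $\mathcal E_i$ occurs and $v$ is not selected after round $i$ are pairwise disjoint, and each implies $v\in I$. By~\eqref{eq:tilt} and Lemma~\ref{lem:life},
\[
\Prob(v\in I)\ge(1-\eta)\sum_{i<J_v}\Prob(\mathcal E_i)\ge(1-o(1))\,a\,\E_v[h\tau]\ge(1-3\eps)a\lambda.
\]
As $a\lambda=L/\max\{d(v),\Delta/K\}$, this proves \ref{it:marginal}.

A vertex is selected in any given round with probability at most $ha$, so it belongs to $I$ with probability at most $2Ka$. For distinct $x,y$, the probability that $x$ is selected in some round and $y$ in the same or a later round is at most $2Ka\eta$. Hence
\[
\E|I\cap N(v)|^2\le2Ka\Delta+4Ka\eta\Delta^2\le\Delta^{1-\eps/3},
\]
which proves \ref{it:moment}.

Finally, generate all selections and flips of $x$ from a sequence of independent uniform variables attached to $x$. The value $\widetilde w_{i+1}(u)$ and the bonus $B_{i+1}(u)$ are determined by these variables and by the earlier weights and bonuses at vertices within distance two of $u$. In view of \ref{R2}, distance three suffices for $w_{i+1}(u)$. By induction, the event $\{v\in I\}$ is determined by the variables within distance $3J\le K^{14}$ of $v$. This proves \ref{it:range}.
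\end{proof}

\section{Concluding remarks}\label{sec:remarks}
The proof of Theorem~\ref{thm:ramsey} applies Shearer's constant at every step of the induction on $r$. It gives nothing new for $r=3$, where improving~\eqref{eq:shearer} by a constant factor remains a central open problem.

The exponent $2/3$ comes from balancing the last two estimates in Lemma~\ref{lem:rare}, and we have no reason to think that it is optimal. Some restriction is necessary: a graph with $b(G)=b$ may contain $K_{b+2}$, so the conclusion of Theorem~\ref{thm:chi} requires $b=O(\Delta/\log\Delta)$.

\begin{question}
Does $\chi(G)\le(1+o(1))\Delta/\log\Delta$ hold whenever $G$ has maximum degree $\Delta$ and $b(G)=o(\Delta/\log\Delta)$?
\end{question}

A positive answer would contain both Theorem~\ref{thm:chi} and the independence bound of~\cite{CJMS}. Our proof of Theorem~\ref{thm:chi} removes whole color classes in batches, so it does not apply to list coloring. It would be interesting to prove the same bound for the list chromatic number, as Molloy~\cite{Mol} did for triangle-free graphs.

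\end{document}
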